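\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\lo}{\rightarrow}
\newcommand{\black}{{\blacksquare}}
\newcommand{\mdim}{{\rm mdim}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cN}{{\cal N}}

\begin{document}

\title{\bf An Alexandroff theorem for mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mean dimension of any action of an infinite countable amenable group on a
compact metric space equals its mean cohomological dimension with respect to complex cobordism.
Complex cobordism cannot be replaced by ordinary cohomology, by connective $K$-theory, or by any
other connective ring spectrum that fails to detect nilpotence, even for minimal homeomorphisms
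of finite mean dimension.
\\
{\bf Math. Subj. Class.:} 37B05 (54F45, 55M10, 55N22)
\end{abstract}

\section{Introduction}

This note gives a cohomological description of mean dimension that holds for every system.

\begin{theorem}
\label{main}
Let an infinite countable amenable group $G$ act on a compact metric space $X$. Then
$\mdim\, X=\mdim_{MU}X$, where $MU$ is the spectrum of complex cobordism. The same equality holds
with stable cohomotopy in place of $MU$.
\end{theorem}

Here are the definitions. Covers are finite and open, and $D(\cU)$ is the least dimension of the
nerve of a refinement of $\cU$. For a finite $F\subset G$ put $\cU^F=\bigvee_{g\in F}g^{-1}\cU$.
Recall \cite{gromov,lw} that
$$\mdim\, X=\sup_\cU\,\lim_F\, D(\cU^F)/|F|,$$
where $F$ becomes more and more left invariant.

Let $E$ be a connective spectrum; the cohomology of compact pairs is always \v{C}ech cohomology.
Let $\cN$ be the nerve of $\cU$. For a closed $A\subset X$ let $\cN_A\subset\cN$ consist of the
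simplices whose members have a common point in $A$. For closed sets $B\subset A$, a canonical map
$X\lo\cN$ induces homomorphisms
\begin{equation}
\label{canonical}
E^n(\cN_A,\cN_B)\lo E^n(A,B).
\end{equation}
Let $D_E(\cU)$ be the largest $n\geq 0$ for which one of them is non-zero, or $0$ if there is no
such $n$. Refining $\cU$ does not decrease $D_E(\cU)$, and hence $D_E(\cU)\leq D(\cU)$. For
ordinary cohomology, $\sup_\cU D_E(\cU)$ is the usual cohomological dimension of $X$. Set
$$\mdim_E X=\sup_\cU\,\limsup_F\, D_E(\cU^F)/|F|.$$

The model for Theorem \ref{main} is Alexandroff's theorem that a finite-dimensional compactum
has equal covering and integral cohomological dimensions. Other parts of dimension theory have
been carried over to mean dimension. One is the countable sum theorem, due in this setting to
Levin \cite{levin}, whose paper prompted this note. Cohomology has so far supplied lower bounds.
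Gromov \cite{gromov} used it for subshifts and Tsukamoto \cite{tsukamoto} for full shifts.
Hirshberg and Phillips \cite{hp} defined an invariant by cup products of translates and asked
whether it equals the mean dimension of certain subshifts. We know of no earlier cohomological
formula for the mean dimension of a general system. The obstacle is that Alexandroff's argument
removes one dimension for each change of scale, while here a definite proportion of the
dimensions of $\cU^F$ has to be removed using a scale that does not depend on $F$.

The classes that detect mean dimension are explicit. Put $I=[-1,1]$. For an affine map
$\psi:I^M\lo\re^c$ let $B(\psi)$ be the union of the closed faces of $I^M$ on which $\psi$ has no
zero. For a map $f:Y\lo I^M$ let
$$[\psi f]\in MU^c\big(Y,f^{-1}B(\psi)\big)$$
be the pullback of the standard generator of $MU^c(\re^c,\re^c\setminus 0)$. For a map $f$
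defined on $X$ write $f^F(x)=(f(gx))_{g\in F}$.

\begin{theorem}
\label{affine}
Let $G$ and $X$ be as in Theorem \ref{main} and let $0<d<\mdim\, X$. There is a map
$f:X\lo I^m$ such that, for every sufficiently invariant $F$, some affine map
$\psi:(I^m)^F\lo\re^c$ with $c\geq d|F|$ satisfies $[\psi f^F]\neq0$.
\end{theorem}

Thus mean dimension is always witnessed by essential maps to cubes that are made of linear
combinations of the translates of finitely many functions.

As an application we get the counterpart of the formula $\dim (X\times I)=\dim X+1$. Call a
$G$-system $Y$ {\bf cubical} if for every $d<\mdim\, Y$ there are a map $h:Y\lo I^k$ and a F\o lner
sequence of sets $F$ such that $h^F$, followed by the projection onto some set of at least $d|F|$
coordinates, has a continuous section. Full shifts over polyhedra are cubical.

\begin{theorem}
\label{product}
If $Y$ is cubical then $\mdim (X\times Y)=\mdim\, X+\mdim\, Y$ for every $G$-system $X$. In
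particular, $\mdim(X\times [0,1]^G)=\mdim\, X+1$.
\end{theorem}

Additivity is known for powers of one system \cite{jq}, and it fails in general, as the shifts
over two Pontryagin surfaces show.

The appearance of $MU$ is forced. By a Morava $K$-theory we mean one of the spectra $K(n)$,
$0\leq n\leq\infty$, at some prime. A ring spectrum $E$ detects nilpotence exactly when
$E\wedge K\neq0$ for all Morava $K$-theories $K$ \cite{hs}.

\begin{theorem}
\label{sharp}
Let $E$ be a ring spectrum such that $E\wedge K=0$ for some Morava $K$-theory $K$. Then there is
a minimal system $(X,\z)$ with $1/2\leq\mdim\, X\leq 2$ such that $\mdim_{E'}X=0$ for every
connective $E$-module $E'$.
\end{theorem}

This applies to ordinary cohomology with all coefficient groups at once ($K=K(1)$), to connective
$K$-theory ($K=K(2)$), and to topological modular forms ($K=K(3)$). So finiteness of mean
dimension, unlike finiteness of covering dimension, does not make ordinary cohomology sufficient.
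Theorem \ref{sharp} gives a necessary condition for $E$ to compute mean dimension; we do not
claim that it is sufficient.

Theorems \ref{main}--\ref{product} follow from a statement without dynamics. A {\bf deformation}
of $f:Y\lo I^M$ is a map $g:Y\lo I^M$ with $g_i(y)=f_i(y)$ whenever $f_i(y)=\pm1$. Equivalently,
$g(y)$ lies in the smallest face containing $f(y)$. The {\bf width} $w(f)$ is the least $j$ such
that $f$ has a deformation into the $j$-skeleton of the cube. Write $f^L:Y^L\lo I^{ML}$ for the
Cartesian power of $f$.

\begin{theorem}
\label{compression}
For every $0<\theta<1$ there is $0<\eta<1$ with the following property. Let $Y$ be compact metric
and let $f:Y\lo I^M$ satisfy $[\psi f]=0$ for every affine $\psi:I^M\lo\re^c$ with
$c\geq(1-\theta)M$. Then $w(f^L)\leq(1-\eta)ML$ for all large $L$.
\end{theorem}

It is important that $\eta$ depends neither on $M$ nor on $Y$. The proof rests on two known
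results. The second one is a quantitative form of the nilpotence theorem \cite{dhs}.

\begin{theorem}
{\rm (Kashin \cite{kashin})}
\label{kashin}
For every $0<\theta<1$ there is $\kappa$ such that each $\re^M$ has a subspace of dimension at
least $(1-\theta)M$ on which $\sqrt M\,\|u\|_2\leq\kappa\|u\|_1$.
\end{theorem}

\begin{theorem}
{\rm (Hopkins--Smith; see \cite{hps,mathew} and \cite[Appendix B]{bhs})}
\label{curve}
Fix a prime $p$ and $\epsilon>0$. For all large $k$ and all connective $p$-local spectra $Z$,
every element of $\pi_k Z$ of $MU$-Adams filtration at least $\epsilon k$ is zero.
\end{theorem}

The closest earlier work is OpenAI's proof of the Phillips--Toms formula for minimal
homeomorphisms \cite{o1,o2}; see \cite{en} for other actions. There the powers of a cube-valued
map are compressed, with the boundary data fixed, assuming an embedding of vector bundles over an
auxiliary parameter space. The idea of compressing powers by quantitative nilpotence comes from
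that work. Proposition \ref{filtered} below is a dual form of the coherent vanishing theorem of
\cite{o1}; we include a proof. What is new in Theorem \ref{compression} is the hypothesis, of which
only one instance is used: the vanishing of a single class of a closed pair in $Y$ itself.
Kashin's theorem makes this possible, in the way it produces neighborly centrally symmetric
polytopes \cite{ln}. The proof of Theorem \ref{sharp} combines the method of Dranishnikov's
solution of Alexandroff's problem \cite{dranishnikov} with the decomposition of a complex as a
local join of complexes of small dimension, which goes back to Gromov (see \cite{bb}).

Section 2 deduces Theorems \ref{main}--\ref{product} from Theorem \ref{compression}, which is
proved in Section 3. Theorem \ref{sharp} is proved in Section 4.

\section{Proof of Theorems \ref{main}, \ref{affine} and \ref{product}}

We assume Theorem \ref{compression} and begin by relating covers to cubes. Clearly
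$w(f,f')\leq w(f)+w(f')$, and precomposing with a map does not increase the width. For
$f:X\lo I^M$ let $\cS(f)$ be the join of the covers $\{\{f_i>-1\},\{f_i<1\}\}$, $1\leq i\leq M$.
Note that $\cS(f^F)=\cS(f)^F$.

\begin{proposition}
\label{stars}
Let $B$ be a union of faces of $I^M$. Then $f:(X,f^{-1}B)\lo(I^M,B)$ factors, up to homotopy,
through the canonical map to the pair $(\cN,\cN_{f^{-1}B})$ of the cover $\cS(f)$.
\end{proposition}
{\bf Proof.} The members of $\cS(f)$ are indexed by the vertices $v$ of the cube, and $x$ belongs
to the member of $v$ exactly when $v$ is a vertex of the smallest face containing $f(x)$. This
indexing extends linearly to a map $\cN\lo I^M$, which sends $\cN_{f^{-1}B}$ into $B$. Its
composition with a canonical map is a deformation of $f$, so it is linearly homotopic to $f$ as a
map of pairs. $\black$

\begin{proposition}
\label{model}
One can assign to each cover $\cU$ a map $f_\cU:X\lo I^{D(\cU)+1}$ so that
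$$D(g_1^{-1}\cU_1\vee\dots\vee g_k^{-1}\cU_k)\leq w(f_{\cU_1}g_1,\dots,f_{\cU_k}g_k)$$
for all covers $\cU_1,\dots,\cU_k$ and all $g_1,\dots,g_k\in G$.
\end{proposition}
{\bf Proof.} Take a refinement of $\cU$ whose nerve has dimension $D(\cU)$. The open stars of the
barycentric subdivision of this nerve give a refinement that splits into $D(\cU)+1$ families
$\cV_i$ of disjoint open sets. Choose maps $\phi_V:X\lo[0,1]$ supported in its members $V$, with
$\max_V\phi_V=1$ everywhere. Let the $i$-th coordinate of $f_\cU$ be
$2\sum_{V\in\cV_i}\phi_V-1$.

Let $h$ be a deformation of $f_\cU$. For $V\in\cV_i$ put $\phi'_V=(h_i+1)/2$ on $V$ and
$\phi'_V=0$ elsewhere. This function vanishes where $\phi_V$ does, so it is continuous, and it
equals $1$ where $\phi_V$ does. At any point, the number of values $\phi'_V$ in $(0,1)$ is at most
the number of values $h_i$ in $(-1,1)$.

Apply this to the $k$ components of a deformation of $(f_{\cU_j}g_j)_j$ into the $w$-skeleton.
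All the resulting functions $\phi'_V$ together map $X$ into the $w$-skeleton of a cube. Each fiber
of this map lies in a member of the join, because for each $j$ one of the corresponding functions
equals $1$ on the fiber. Hence the join has $D\leq w$ by \cite[Proposition 2.4]{lw}. $\black$

\medskip
We use the quasi-tiling theorem in the following form.

\begin{proposition}
{\rm (\cite{ow})}
\label{tiling}
For every F\o lner sequence and $\epsilon>0$ there are finitely many members of the sequence with
the following property. Every sufficiently invariant $F$ contains right translates of these
members which cover all but $\epsilon|F|$ elements of $F$ and whose cardinalities add up to at most
$(1+\epsilon)|F|$.
\end{proposition}

\noindent
{\bf Proof of Theorem \ref{affine}.} Take a cover $\cU$ with $\rho=\lim_F D(\cU^F)/|F|>d$ and put
$b=D(\cU)+1$. Choose $0<\theta<1$ with $d<(1-\theta)\rho$, and let $\eta$ be given by Theorem
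\ref{compression}. Write $\rho_1=(\rho+\epsilon)(1+\epsilon)+b\epsilon$, where $\epsilon>0$ is so
small that
\begin{equation}
\label{eps}
(1-\theta)(\rho-\epsilon)\geq d\qquad{\rm and}\qquad
(1-\eta)(1+\epsilon)\rho_1+b\epsilon<\rho.
\end{equation}
By Proposition \ref{tiling} there are tiles $S_1,\dots,S_k$ with
$D(\cU^{S_j})+1\leq(\rho+\epsilon)|S_j|$. After right translations each of them contains the
identity. Let $f$ consist of $f_\cU$ and the maps $f_{\cU^{S_j}}$.

Tile a sufficiently invariant $F$ by distinct translates $S_jg\subset F$. Let $h_F:X\lo I^{M_F}$
consist of the maps $f_{\cU^{S_j}}g$ for these translates and the maps $f_\cU g$ for the uncovered
elements $g\in F$. Then $h_F$ is $f^F$ followed by a coordinate projection. By Proposition
\ref{model},
$$(\rho-\epsilon)|F|\leq D(\cU^F)\leq M_F\leq\rho_1|F|.$$

Suppose that $f$ does not have the required property. Then there is a F\o lner sequence of sets
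$F$ as above such that $[\psi f^F]=0$ for all affine $\psi$ with at least $d|F|$ components. By
(\ref{eps}) we have $(1-\theta)M_F\geq d|F|$. Composing affine maps with the coordinate projection,
we see that each $h_F$ satisfies the hypothesis of Theorem \ref{compression}.

Apply Proposition \ref{tiling} to this sequence, and call the tiles $T_1,\dots,T_l$. Tile a
sufficiently invariant $F$ using $L_j$ translates $T_jg$ of each $T_j$. For a fixed $j$, the list
of the maps $h_{T_j}g$ factors through the power $(h_{T_j})^{L_j}$. So its width is at most
$(1-\eta)M_{T_j}L_j+O(1)$, where the constant does not depend on $F$. Each uncovered element of $F$
contributes at most $b$. Proposition \ref{model} now gives
$$D(\cU^F)\leq\big((1-\eta)(1+\epsilon)\rho_1+b\epsilon\big)|F|+O(1).$$
Since $G$ is infinite, $|F|\lo\infty$, and this contradicts (\ref{eps}). $\black$

\medskip\noindent
{\bf Proof of Theorem \ref{main}.} We have $\mdim_E X\leq\mdim\, X$ for every connective $E$. Let
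$0<d<\mdim\, X$ and take $f$ from Theorem \ref{affine}. By Proposition \ref{stars}, the non-zero
class $[\psi f^F]$ lies in the image of (\ref{canonical}) for the cover $\cS(f)^F$. Hence
$D_{MU}(\cS(f)^F)\geq d|F|$ for all sufficiently invariant $F$. The class $[\psi f^F]$ is the image
of a stable cohomotopy class that also comes from the nerve, so the same bound holds for stable
cohomotopy. $\black$

\medskip\noindent
{\bf Proof of Theorem \ref{product}.} The mean dimension of a product lies between the maximum
and the sum of the mean dimensions of the factors \cite{levin,lw}. So we may assume that both
summands are positive. Let $0<d<\mdim\, X$ and $0<d'<\mdim\, Y$. Take $f$ from Theorem
\ref{affine}, and take $h$ and the sets $F$ from the definition of a cubical system. Let
$s:I^J\lo Y$ be a section over a set $J$ of at least $d'|F|$ coordinates, and let $\psi$ be given
by Theorem \ref{affine}.

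Put $\psi'=\psi\times{\rm pr}_J$. The pullback of $[\psi'(f\times h)^F]$ under
${\rm id}\times s$ lies in the cobordism of the pair
$\big(X,(f^F)^{-1}B(\psi)\big)\times(I^J,\partial I^J)$. It is the $|J|$-fold suspension of
$[\psi f^F]$, so it is not zero. By Proposition \ref{stars},
$D(\cS(f\times h)^F)\geq(d+d')|F|$, and the theorem follows. $\black$

\section{Proof of Theorem \ref{compression}}

Call an affine map $\psi:I^M\lo\re^c$ {\bf regular} if $0$ is an interior point of $\psi(\sigma)$
for every face $\sigma\not\subset B(\psi)$.

\begin{proposition}
\label{neighborly}
For every $0<\theta<1$ there is $\gamma=\gamma(\theta)>0$ such that for all $M$ and all
$1\leq c\leq\lceil(1-\theta)M\rceil$ there is a regular $\psi:I^M\lo\re^c$ with
$\dim B(\psi)\leq(1-\gamma)M$.
\end{proposition}
{\bf Proof.} Let $W$ be a $c$-dimensional subspace of the one in Theorem \ref{kashin}, let $\psi$
be the orthogonal projection onto $W$, and put $\gamma=1/(9\kappa^2)$. Consider a face $\sigma$
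obtained by fixing a set $S$ of at most $\gamma M$ coordinates. For $0\neq u\in W$ we have
$\sum_{i\in S}|u_i|\leq\sqrt{\gamma M}\,\|u\|_2\leq\|u\|_1/3$, and therefore
$$\max_{y\in\sigma}\,\langle u,\psi(y)\rangle\geq\|u\|_1-2\sum_{i\in S}|u_i|>0.$$
Thus $0$ is interior to $\psi(\sigma)$. Now subtract from $\psi$ a small vector that lies on the
boundary of none of the polytopes $\psi(\tau)$, where $\tau$ runs over all faces. The new map is
regular and still has a zero on every face of codimension at most $\gamma M$. $\black$

\begin{proposition}
\label{regular}
Let $\psi$ be regular and let $B=B(\psi)$.

{\rm (1)} For every face $\sigma\not\subset B$, the map $\psi:\sigma\cap B\lo\re^c\setminus0$ is a
homotopy equivalence.

{\rm (2)} Let $Z$ be compact and let $h:Z\lo I^M$ be a map. If some map $t:Z\lo\re^c\setminus0$
agrees with $\psi h$ on $h^{-1}B$, then $h$ has a deformation into $B$.
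\end{proposition}
{\bf Proof.} Each face $\sigma\not\subset B$ has a zero of $\psi$ in its relative interior. Radial
projection from this zero to $\partial\sigma$ multiplies $\psi$ by positive numbers. Performing
these projections in order of decreasing dimension gives a deformation retraction $r$ of
$I^M\setminus\psi^{-1}(0)$ onto $B$ that preserves every face.

Over a small sphere around $0$, the map $\psi|_\sigma$ has an affine section. Linear homotopies
then show that $\psi:\sigma\setminus\psi^{-1}(0)\lo\re^c\setminus0$ is a homotopy equivalence.
This proves (1).

For (2), let $\sigma(z)$ be the smallest face containing $h(z)$. There is $y\in\sigma(z)$ with
$\langle\psi(y),t(z)\rangle>0$. Indeed, if $\sigma(z)\subset B$ we take $y=h(z)$, and otherwise we
use regularity. The same $y$ serves all points $z'$ near $z$, because
$\sigma(z')\supset\sigma(z)$. The conditions on $y$ are convex, so a partition of unity produces a
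deformation $h'$ of $h$ with $\langle\psi h',t\rangle>0$. Then $rh'$ is as required. $\black$

\medskip
Regard a map of spectra $A_0\lo A$ as a filtered spectrum, with $A_0$ in filtration $0$ and $A$ in
all positive filtrations. The $j$-th stage $A^L_j$ of its $L$-th smash power is the homotopy
colimit of the smash products in which at most $j$ factors are $A$ and the others are $A_0$.

\begin{proposition}
\label{filtered}
Let $A_0\lo A$ be a map of finite spectra, and let $x\in\pi_0A$ have zero image in
$MU_0(A/A_0)$. Then for all large $L$ the class $x^{\wedge L}$ lifts to
$A^L_{\lfloor L/2\rfloor}$.
\end{proposition}
{\bf Proof.} Let $S$ be the sphere spectrum, and let $S_0\lo S$ be the pullback of $A_0\lo A$ along
$x$. Put $Q_j=S/S^L_j$ and $Q_{-1}=S$. It suffices to show that $S\lo Q_{\lfloor L/2\rfloor}$ is
null.

By hypothesis, $MU\wedge S_0\lo MU$ has an $MU$-linear section. As a filtered $MU$-module, this
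arrow is therefore the sum of the unit $(MU=MU)$ and an arrow $(Z\lo0)$. So its $L$-th power is the
sum of the unit and of modules having a factor $(Z\lo0)$. The structure maps of a filtered module
form a map from its shift to itself, and on a smash product this map is induced from any one
factor. On $(Z\lo0)$ it is null. Hence every summand other than the unit has null structure maps
and zero last stage. The unit contributes nothing to $MU\wedge Q_j$ for $j\geq0$. It follows that
each map $Q_{j-1}\lo Q_j$, $j\geq0$, becomes null after smashing with $MU$.

Thus $S\lo Q_{\lfloor L/2\rfloor}$ has $MU$-Adams filtration at least $L/2$. If $S_0$ is
$(-k)$-connective with $k\geq1$, the target is $(-kL)$-connective. By Theorem \ref{curve}, for each
prime $p$ our map is $p$-locally null when $L$ is large.

Only finitely many primes have to be treated in this way. Indeed, the image of $x$ in
$\pi_0(A/A_0)$ is rationally zero, so it has finite order. At a prime not dividing this order,
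$S_0\lo S$ has a section, and already $S\lo Q_0$ is null. So for large $L$ our map is null at
every prime, and hence it is null. $\black$

\medskip
Now let $Y$ be a compact polyhedron and let $f:Y\lo I^M$ be piecewise linear. We use diagrams of
spaces and of spectra indexed by the faces $\sigma$ of the cube. Triangulate $Y$ so that all the
sets $Y_\sigma=f^{-1}\sigma$ are subcomplexes. A simplex lies in $Y_\sigma$ exactly when $\sigma$
contains a certain smallest face. So the diagram $(Y_\sigma)$ consists of finitely many free cells,
and natural maps and homotopies out of it can be built one simplex at a time. In particular:
\begin{itemize}
\item the spectrum of natural maps from $(\Sigma^\infty Y_{\sigma+})$ to a diagram of finite
spectra is finite;
\item an objectwise equivalence of targets induces an equivalence of such spectra;
\item by Freudenthal's theorem, a stably null natural map becomes null after finitely many
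suspensions.
\end{itemize}

Let $C$ be a union of faces. Say that $f$ is {\bf stably compressible} into $C$ if the natural map
$Y_{\sigma+}\lo\sigma/(\sigma\cap C)$ induced by $f$ is stably null as a map of diagrams. Here
$\sigma/\emptyset=\sigma_+$.

\begin{proposition}
\label{unstable}
If $f$ is stably compressible into $C$, then there are a cube $T=I^s$ and a map
$$H:Y\times T\lo (C\times T)\cup(I^M\times\partial T)$$
such that $H(Y_\sigma\times T)\subset\sigma\times T$ for all $\sigma$, and $H(y,t)=(f(y),t)$ for
$t\in\partial T$.
\end{proposition}
{\bf Proof.} Choose $s$ so that the $(s-1)$-fold suspension of the natural map is null. Let $T'$
be $\partial T$ with one open facet removed, and put
$$R_\sigma=((\sigma\cap C)\times T)\cup(\sigma\times\partial T),\qquad
R'_\sigma=((\sigma\cap C)\times T)\cup(\sigma\times T').$$
The space $R'_\sigma$ deformation retracts onto $\sigma\times T'$, so it is contractible. Hence
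$$R_\sigma\lo R_\sigma/R'_\sigma=\Sigma^{s-1}\big(\sigma/(\sigma\cap C)\big)$$
is a homotopy equivalence. Compose it with the natural map
$f\times{\rm id}:Y_\sigma\times\partial T\lo R_\sigma$. The composition factors through the
$(s-1)$-fold suspension above, so it is naturally null-homotopic and extends naturally over
$Y_\sigma\times T$. Therefore $f\times{\rm id}$ itself extends to a natural map
$Y_\sigma\times T\lo R_\sigma$. This extension is $H$. $\black$

\medskip\noindent
{\bf Proof of Theorem \ref{compression}.} Put $\gamma=\gamma(\theta)$, $\gamma'=\gamma(1/2)$ and
$c=\lceil(1-\theta)M\rceil$. Take $\psi$ from Proposition \ref{neighborly} and let $B=B(\psi)$. By
hypothesis $[\psi f]=0$.

{\it Reduction to a polyhedron.} Embed $Y$ in $I^M\times I^{\mathbb N}$ so that $f$ is the first
projection. Then $Y$ is a decreasing intersection of sets, each of which is a compact polyhedron
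in some $I^{M+k}$ times the remaining factors. By continuity of \v{C}ech cohomology, the class of
$\psi$ already vanishes on one of these polyhedra. The map $f$ factors through this polyhedron. So
we may assume that $Y$ is a polyhedron and that $f$ is piecewise linear.

{\it A power of $f$ is stably compressible.} For a union of faces $C$, let $\Phi_f(C)$ be the
spectrum of natural maps $\Sigma^\infty Y_{\sigma+}\lo\Sigma^\infty(\sigma\cap C)_+$. Put
$A_0=\Phi_f(B)$ and $A=\Phi_f(I^M)$, and let $x\in\pi_0A$ be the class of $f$.

By Proposition \ref{regular}(1), $\psi$ identifies the diagram $\sigma/(\sigma\cap B)$, up to
objectwise equivalence, with the diagram equal to $S^c$ for $\sigma\not\subset B$ and to a point
for $\sigma\subset B$. A natural map from $(Y_\sigma)$ to the latter diagram is just a map
$Y/f^{-1}B\lo S^c$. So $A/A_0$ is the spectrum of stable maps $Y/f^{-1}B\lo S^c$, and the image of
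$x$ in $MU_0(A/A_0)$ is $[\psi f]=0$.

By Proposition \ref{filtered}, $x^{\wedge L}$ lifts to $A^L_{\lfloor L/2\rfloor}$ for some $L$. Let
$C\subset I^{ML}$ be the set of points having at least $L/2$ of their $L$ components in $B$. Taking
products of natural maps gives a map $A^L_{\lfloor L/2\rfloor}\lo\Phi_{f^L}(C)$, compatible with
the map $A^{\wedge L}\lo\Phi_{f^L}(I^{ML})$, and the latter sends $x^{\wedge L}$ to the class of
$f^L$. Hence $f^L$ is stably compressible into $C$.

Write $Y_0=Y^L$, $f_0=f^L$ and $M_0=ML$. Then $\dim C\leq(1-\gamma/2)M_0$. Let $s$ and $H$ be
given by Proposition \ref{unstable} for $f_0$ and $C$.

{\it A power of $f$ is compressible.} We have no control over $s$, so we shall use the same $s$
suspension coordinates many times. Take $k$ with $kM_0\geq2s$. By Proposition \ref{neighborly}
there is a regular $\psi':I^{kM_0}\lo\re^s$ such that $B'=B(\psi')$ has dimension at most
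$(1-\gamma')kM_0$. Let $Z=Y_0^{2k}$, with coordinates $y_1,\dots,y_{2k}$, and put
$$h=\big(f_0(y_{k+1}),\dots,f_0(y_{2k})\big),\qquad t_0=\psi'h.$$
Give $\re^s$ the maximum norm, and choose numbers
$\min_{B'}|\psi'|>\delta_1>\dots>\delta_k>0$. For $b=1,\dots,k$ define $g_b:Z\lo I^{M_0}$ and
$t_b:Z\lo\re^s$ by
$$
(g_b,\ t_b/\delta_b)=
\begin{cases}
H(y_b,\ t_{b-1}/\delta_b)&\text{where } |t_{b-1}|\leq\delta_b,\\
(f_0(y_b),\ t_{b-1}/\delta_b)&\text{where } |t_{b-1}|\geq\delta_b.
\end{cases}
$$
The two formulas agree where both apply, and $g_b$ is a deformation of $f_0(y_b)$. The open sets
$O_b=\{|t_b|<\delta_b\}$ decrease with $b$, and $g_b(O_b)\subset C$. Also $t_k=t_0$ on $h^{-1}B'$.

On $Z\setminus O_k$ the map $t_k$ has no zero. By Proposition \ref{regular}(2), the restriction of
$h$ to this closed set has a deformation into $B'$. By Tietze's theorem, applied to each
coordinate, it extends to a deformation $h'$ of $h$ on all of $Z$.

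Now $(g_1,\dots,g_k,h')$ is a deformation of $f_0^{2k}$. It maps $O_k$ into $C^k\times I^{kM_0}$
and $Z\setminus O_k$ into $I^{kM_0}\times B'$. Hence
$$w(f^{2kL})\leq(1-2\eta)\,2kLM,\qquad{\rm where}\quad 2\eta=\min(\gamma/4,\gamma'/2).$$
The number $\eta$ depends only on $\theta$. Since the width is subadditive, the theorem follows.
$\black$

\section{Proof of Theorem \ref{sharp}}

In this section $E$ and $K$ are as in the theorem, and $E'$ is any connective $E$-module. We use
that $K$ is a ring spectrum whose coefficients form a graded field, so that it has a K\"unneth
isomorphism.

\begin{proposition}
\label{cell}
There are a simplex $\Delta=\Delta^c$, a compact polyhedron $V\supset\partial\Delta$, and a
piecewise linear map $\pi:V\lo\Delta$ with the following properties. The map $\pi$ is the identity
on $\partial\Delta$, and $\pi^{-1}(\partial\Delta)=\partial\Delta$. For every finite pointed
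complex $Z$, the map $(V/\partial\Delta)\wedge Z\lo(\Delta/\partial\Delta)\wedge Z$ is injective in
$K$-cohomology and zero in $E'$-cohomology.
\end{proposition}
{\bf Proof.} Since $E\wedge K=0$, the fiber of the unit $S\lo E$ maps to $S$ by an isomorphism in
$K$-homology. This fiber is a filtered colimit of finite spectra. So there is a map $g$ from a
finite spectrum to $S$ that is onto in $K$-homology and whose composition with the unit of $E$ is
null. The first property makes $g\wedge{\rm id}_Z$ injective in $K$-cohomology. The second makes
it zero in $E'$-cohomology.

For large $c$, the $(c-1)$-fold suspension of $g$ is represented by a simplicial map from a finite
complex to a triangulation of $\partial\Delta^c$. Let $V$ be its mapping cone, triangulated with
$\partial\Delta$ as a full subcomplex. Let $\pi$ send all the other vertices to the barycenter of
$\Delta$. Then $V/\partial\Delta\lo\Delta/\partial\Delta$ represents a suspension of $g$. $\black$

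\medskip
The next proposition removes almost all the cohomology of a complex, at a cost in dimension that
does not depend on the complex.

\begin{proposition}
\label{modification}
For every $\delta>0$ there is $e$ such that every finite simplicial complex $Q$ admits a compact
semialgebraic set $P$ and a semialgebraic map $\pi:P\lo Q$ with the following properties.

{\rm (1)} $\dim P\leq\dim Q+e$.

{\rm (2)} The map $K^*(A,B)\lo K^*(\pi^{-1}A,\pi^{-1}B)$ is injective for all subcomplexes
$B\subset A$ of $Q$.

{\rm (3)} For all $L$, all subcomplexes $B\subset A$ of the product cell complex $Q^L$, and all
$n>L(\delta\dim Q+e)$, the map $\pi^L$ pulls $E'^n(A,B)$ back to zero.
\end{proposition}
{\bf Proof.} Take $\Delta$ and $V$ from Proposition \ref{cell}, and choose $t$ with
$(c/(c+1))^t\leq\delta$. Consider the rooted tree of depth $t$ in which every inner node has $c+1$
children. Let $\Lambda$ be its set of leaves, and let $\nu_1,\dots,\nu_r$ be its inner nodes. A
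point $a\in\Delta^r$ prescribes transition probabilities $a_j\in\Delta$ at each $\nu_j$. It thus
defines a probability vector $\phi(a)$ on $\Lambda$, by multiplication along paths. The map $\phi$
is onto the simplex of all probability vectors. Its fibers are products of simplices, because
$a_j$ is determined by $\phi(a)$ when $\nu_j$ has positive mass and is arbitrary otherwise.

Put $q=\dim Q$. Replace $Q$ by its barycentric subdivision, and color the vertices with $q+1$
colors that are distinct on each simplex. Distribute the colors among the leaves, at most
$\lceil(q+1)/(c+1)^t\rceil$ to each leaf. Adding up barycentric coordinates assigns to each
$x\in Q$ a probability vector $\mu(x)$ on $\Lambda$. For $0\leq j\leq r$ let
$$P^{(j)}=\{(x,a)\in Q\times V^j\times\Delta^{r-j}:\
\mu(x)=\phi(\pi a_1,\dots,\pi a_j,a_{j+1},\dots,a_r)\},$$
and put $P=P^{(r)}$. The projection to $Q$ factors as $P^{(r)}\lo\dots\lo P^{(0)}\lo Q$. Property
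(1) holds for any $e\geq r\dim V$.

Consider the step $P^{(j)}\lo P^{(j-1)}$. It is a homeomorphism over the complement of the open
set $U=\{a_j\notin\partial\Delta\}$. Let $Z\subset U$ be the set where $a_j$ is the barycenter.
There is a homeomorphism ${\rm int}\,\Delta\times Z\lo U$, defined as follows. Given
$u\in{\rm int}\,\Delta$ and $(x,a)\in Z$, replace $a_j$ by $u$, and multiply by $(c+1)u_i$ the
barycentric coordinates of $x$ whose leaves descend from the $i$-th child of $\nu_j$. This changes
neither the open simplex containing $x$ nor the other coordinates of $a$. Over $U$ our step is
$$\pi\times{\rm id}:(V\setminus\partial\Delta)\times Z\lo{\rm int}\,\Delta\times Z.$$

Let $W\subset P^{(j-1)}$ be a locally closed semialgebraic set whose intersection with $U$ is a
union of slices ${\rm int}\,\Delta\times\{z\}$. Compare the exact sequences, in cohomology with
compact supports, of $W\cap U\subset W$ and of its preimage in $P^{(j)}$. By Proposition
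\ref{cell} we obtain:
\begin{itemize}
\item[(a)] the pullback is injective on $K^*_c(W)$, by the four lemma;
\item[(b)] a class in $E'^*_c(W)$ that vanishes on $W\setminus U$ pulls back to zero.
\end{itemize}

The map $P^{(0)}\lo Q$ has contractible fibers. By the Vietoris--Begle theorem it is a stable
equivalence over every subcomplex. So (2) follows from (a), applied at each step to the preimage
of $A\setminus B$.

If all the $a_j$ lie in $\partial\Delta$, then at most $c^t$ leaves have positive mass. In that
case $x$ lies in the skeleton of $Q$ of dimension $\lfloor\delta(q+1)+c^t\rfloor$. Take
$e\geq\delta+c^t$. A class as in (3) vanishes on the $L$-th power of this skeleton, since $E'$ is
connective. So its pullback to the $L$-th power of $P^{(0)}$ vanishes on the set where all the
$rL$ coordinates $a_j$ lie in $\partial\Delta$.

Now perform the $rL$ steps one after another; (b) holds for each of them by the same argument. We
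claim that after each step the class vanishes on the part of the preimage of $A\setminus B$ where
all the coordinates not yet treated lie in $\partial\Delta$. This follows by induction from (b),
with $W$ the part of the preimage of $A\setminus B$ where the coordinates to be treated after the
current one lie in $\partial\Delta$. After the last step we obtain (3). $\black$

\medskip\noindent
{\bf Proof of Theorem \ref{sharp}.} For a compactum $P$ and $n\geq1$ let
$\Sigma(P,n)=P^\z\times\{0,\dots,n-1\}$. The generator of $\z$ increases the counter by one; on
overflow it resets the counter and shifts the sequence. A point is thus a division of $\z$ into
blocks of length $n$, each labeled by a point of $P$. We have $\mdim\,\Sigma(P,n)\leq(\dim P)/n$.

{\it Construction.} We define compact semialgebraic sets $P_s$, numbers $n_s$, and equivariant
maps $\Sigma_{s+1}\lo\Sigma_s=\Sigma(P_s,n_s)$. At the same time we define sets $J_s$ of places in
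a block of length $n_s$. Let $f_s:P_s\lo I^{J_s}$ denote the map that reads off the labels in $I$
which a block determines at these places. Start with $P_0=I$, $n_0=1$ and $J_0=\{0\}$.

Suppose that stage $s$ has been defined. Let $e_s$ correspond to $\delta_s=2^{-s}$ in Proposition
\ref{modification}. Choose a word $\omega_s$ over $P_s$, of length $l_s$, that contains every word
of length three over a finite $2^{-s}$-dense subset of $P_s$. Choose $L_s$ so large that
$n_{s+1}=(L_s+l_s)n_s$ satisfies
$$e_s/n_{s+1}\leq2^{-s-1},\qquad L_s/(L_s+l_s)\geq1-2^{-s-2}.$$
Let $Q_s$ be a semialgebraic triangulation of $P_s^{L_s}$. We require that its vertex stars have
diameter less than $2^{-s}$ in the maximum metric, and that the preimage of the boundary of the
cube under $f_s^{L_s}$ be a subcomplex. Let $\pi:P_{s+1}\lo Q_s$ be given by Proposition
\ref{modification}, and metrize $P_{s+1}$ so that $\pi$ is $1$-Lipschitz.

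The map $\Sigma_{s+1}\lo\Sigma_s$ replaces a block labeled $y$ by the $L_s$ blocks labeled by
$\pi(y)$, followed by the word $\omega_s$. Let $J_{s+1}$ consist of the copies of $J_s$ in the first
$L_s$ blocks, so that $f_{s+1}=f_s^{L_s}\pi$. Let $X$ be the inverse limit of the systems
$\Sigma_s$.

By our choices, $\dim P_s\leq2n_s$ and $|J_s|\geq n_s/2$ for all $s$. In particular
$\mdim\, X\leq2$. Observe that, for large $s$, two points of $X$ are uniformly close if their images
in $\Sigma_s$ have the same counter and their blocks $-1,0,1$ have $2^{-s}$-close labels. The image
of every point in $\Sigma_s$ contains $\omega_s$. Therefore every orbit is dense, and $X$ is
minimal.

{\it The lower bound.} The generator of $K^*(I^{J_s},\partial I^{J_s})$ has non-zero pullback
under $f_s$. This follows by induction from the K\"unneth formula and Proposition
\ref{modification}(2). A map into $(I^{J_s},\partial I^{J_s})$ from a pair of complexes of dimension
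less than $|J_s|$ can be pushed into the boundary. So Proposition \ref{stars} gives
$D(\cS(f_s))\geq|J_s|$.

Let $\cU$ be the cover $\{\{x_0>-1\},\{x_0<1\}\}$ of $\Sigma_0=I^\z$, and use the same letter for
its preimages. Write $\cU^n$ for $\cU^{\{0,\dots,n-1\}}$. By the previous paragraph,
$D(\cU^{n_s})\geq n_s/2$ on $\Sigma_s$.

Suppose that $D(\cU^n)<n/2$ on $X$ for some $n$. Take a closed shrinking of a refinement that
witnesses this. For large $s$ its image in $\Sigma_s$ has the same nerve, and so does a slight open
enlargement of this image, which still refines $\cU^n$. The enlargement covers the image of
$\Sigma_{s'}$ for all large $s'$. Hence $D(\cU^n)\leq(n-1)/2$ on $\Sigma_{s'}$. By subadditivity,
$D(\cU^{n_{s'}})<n_{s'}/2$ on $\Sigma_{s'}$ for large $s'$, a contradiction. Thus
$\mdim\, X\geq1/2$.

{\it The vanishing of $\mdim_{E'}X$.} Fix a cover $\cV$ of $X$ and a large $s$, and let
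$F\subset\z$ be sufficiently invariant. The values of the counter in $\Sigma_{s+1}$ split $X$ into
finitely many clopen sets. It suffices to consider the homomorphisms (\ref{canonical}) for $\cV^F$
and for closed sets $B\subset A$ lying in one of them, say $X'$.

For points of $X'$, the number of blocks within distance $n_{s+1}$ of $F$ is
$L=|F|/n_{s+1}+o(|F|)$. Let $\varphi:X'\lo Q_s^L$ record the images under $\pi$ of the labels of
these blocks. The map $\varphi$ factors through $\pi^L$. If $s$ is large enough for $\cV$, then the
preimage under $\varphi$ of the open star of each vertex $v$ of $Q_s^L$ lies in a member $U_v$ of
$\cV^F$.

Let $\lambda_v$ be the product of barycentric coordinates associated with $v$, so that $\lambda_v$
is positive exactly on the open star of $v$. Put $\chi=\sum_v\lambda_v[U_v]$. Let $A'$ and $B'$ be
the smallest subcomplexes of $Q_s^L$ containing $\varphi(A)$ and $\varphi(B)$. Then $\chi$ maps
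$(A',B')$ to $(\cN_A,\cN_B)$, and $\chi\varphi$ is a canonical map. So (\ref{canonical}) factors
through the pullback of $E'^n(A',B')$ under $\pi^L$. By Proposition \ref{modification}(3), it is
zero for $n>L(\delta_s\dim Q_s+e_s)$. Since $\dim Q_s\leq2n_{s+1}$, we get
$$\limsup_F\, D_{E'}(\cV^F)/|F|\leq2\delta_s+2^{-s-1}.$$
Letting $s\lo\infty$ gives $\mdim_{E'}X=0$. $\black$

\end{document}
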